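\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Def}{Definition}[section]
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{thm}[Def]{Theorem}
\newtheorem{rmk}[Def]{Remark}
\newcommand{\cut}{\mathbin{\backslash\!\backslash}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\title[Algorithmic classification of spatial surfaces]{An algorithmic classification\\ of compact surfaces in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that decides whether two compact surfaces embedded in $S^3$ are ambient isotopic.
There is no restriction on genus, boundary, orientability or the number of components.
It follows that handlebody-knots of every genus can be classified, and that the number of Reidemeister moves needed between two diagrams of a spatial surface has a computable bound.
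The main step is to show that a compact 3-dimensional submanifold of $S^3$ has finitely many Heegaard surfaces of each genus up to homeomorphism, and that they can be listed without repetition.
\end{abstract}

\maketitle

\section{Introduction}\label{SEC:introduction}
Knot theory has two classical answers to the question of when two knots are the same.
Reidemeister moves give a certificate when they are, and the work of Haken, Hemion and Matveev gives an algorithm that also terminates when they are not~\cite{Matveev}.
For compact surfaces in $S^3$, which are called spatial surfaces, Matsuzaki~\cite{Matsuzaki} gave an answer of the first kind, following Ishii's moves for handlebody-knots~\cite{Ishii}.
In this paper we give an answer of the second kind: ambient isotopy of spatial surfaces is decidable (Theorem~\ref{THM:main}).

The difficulty is that a spatial surface may be compressible.
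If it compresses on both sides, then it is a Heegaard surface of a submanifold $N$ of $S^3$, and the two complementary pieces do not determine how they are glued.
This Heegaard surface may be stabilized, and $N$ may contain essential tori.
We classify all Heegaard surfaces of such a manifold up to homeomorphisms that fix its boundary (Theorem~\ref{THM:Heegaard}).
We allow them to have boundary and to be one-sided, since both cases arise even when we start with a closed surface.

In Section~\ref{SEC:filling} we introduce a move on Morse functions, which lets us compress a Heegaard surface without forgetting its isotopy class.
The main theorems are stated in Section~\ref{SEC:statements}.
Section~\ref{SEC:bounded} is the technical center.
There we simplify a two-parameter family of surfaces until each member has bounded complexity up to homeomorphism.
The main theorems are proved in Section~\ref{SEC:proof}, and they are applied to diagrams in Section~\ref{SEC:diagram}.

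The closest earlier result is due to Baroni~\cite{Baroni}, who solved the problem for closed connected surfaces of genus two.
Like him, we control the homeomorphisms of complementary pieces by characteristic submanifolds.
In arbitrary genus, coloring invariants~\cite{IMM} and a complete group-theoretic invariant~\cite{BPW} are known, but they do not give an algorithm.
For atoroidal manifolds, the finiteness of Heegaard surfaces of given genus is due to Johannson~\cite{Johannson2} and Li~\cite{Li}.
Jaco and Rubinstein announced a finiteness theorem up to homeomorphism (see~\cite{Li}).
Repetitions were removed by Johnson~\cite{Johnson} for manifolds with suitable angled ideal triangulations, and by Colding, Gabai and Ketover~\cite{CGK} for irreducible splittings of non-Haken hyperbolic manifolds.
From these two papers we take the plan of simplifying a two-parameter family and reading the answer from a finite graph.
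Our simplification is a variant of Birkhoff's curve shortening, and we measure its progress with the combinatorial area of Casson and Lackenby~\cite{Lackenby}.

\section{A filling move for Heegaard surfaces}\label{SEC:filling}
We begin with conventions.
Every 3-manifold is compact and oriented, and its components embed in $S^3$; the only exceptions are the covers and doubles used inside proofs.
Homeomorphisms preserve orientations.
Inputs of algorithms are triangulated, while general position arguments are made smoothly.
We write $N\cut\Sigma$ for $N$ cut along $\Sigma$, and $\widetilde\Sigma$ for the copy of the two sides of $\Sigma$ in its boundary.
The number of components of $\Sigma$ is $|\Sigma|$, and $\chi_-(\Sigma)$ is the sum of $\max(0,-\chi)$ over these components.

Let $N$ be connected, let $b\subset\partial N$ be a closed 1-manifold, and let $R$ be the exterior of $b$ in $\partial N$.
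A {\it surface in $(N,b)$} is a properly embedded surface with boundary $b$.
Two such surfaces are {\it equivalent} if they are related by a homeomorphism of $N$ that is the identity on $\partial N$.

\begin{Def}{\rm
A surface $S$ in $(N,b)$ is a {\it Heegaard surface} if $N\cut S$ is obtained from a collar of $\widetilde S$ by attaching 2-handles and 3-handles.
If $S$ is two-sided, its two sides divide $R$ into $R_-$ and $R_+$.
If $S$ is one-sided, it is a one-sided Heegaard surface as in~\cite{Rubinstein}.
}\end{Def}

A {\it Morse section} is a section $f$ of a real line bundle over $N$ with structure group $\{\pm1\}$ that has the following properties.
Its zero set is a regular level and is a surface in $(N,b)$.
Its critical points are non-degenerate and interior.
It has a fixed standard form near $\partial N$, and $|f|\le1$ with equality exactly on $R$.
Over a ball, $f$ is simply a Morse function.
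We put
\[
\cost(f)=\#\{\text{critical points of index 1 or 2}\}-\#\{\text{local extrema}\}.
\]
Add to the zero set a small sphere around each minimum of $|f|$ off the zero set, and then add tubes along the descending arcs of the index 1 points of $|f|$.
The result is a Heegaard surface $H(f)$ with $-\chi(H(f))=\cost(f)-\chi(N)$.
We call $\cost(f)$ the cost of $H(f)$ as well.

Two sections are {\it $k$-equivalent} if they are joined by a generic path whose Morse members have cost at most $k$.
Critical values may cross zero along the path.
Along such a path $H(f)$ changes only by isotopy, except that a birth of a pair of indices 1 and 2 stabilizes it.
Stabilization is unique up to isotopy.
Hence, by standard Cerf theory~\cite{Cerf}, the $k$-equivalence classes correspond to the isotopy classes of Heegaard surfaces of cost $k$, for $k$ of the appropriate parity.

Let $B\subset\operatorname{int}N$ be a ball in general position with respect to $f$.
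The function $f|_{\partial B}$ extends to a function on $B$ without critical points, all of whose regular level components are disks.
This {\it filling} is built by stacking standard blocks along the tree of level curves of $f|_{\partial B}$, and it is unique up to isotopy.
We denote by $f_B$ the section obtained by replacing $f|_B$ with the filling and smoothing.

\begin{lemma}\label{LEM:filling}
If $\cost(f)\le k$, then $\cost(f_B)\le k$, and $f_B$ is $k$-equivalent to $f$.
A generic path of pairs $(f,B)$ with $\cost(f)\le k$ gives a path of sections $f_B$ of cost at most $k$.
\end{lemma}

\begin{proof}
Let $f'$ be the function on $S^3=B\cup B$ made of $f|_B$ and the filling.
A critical point $x$ of $f|_{\partial B}$ becomes a critical point of a glued function exactly when the two halves both increase, or both decrease, away from the sphere at $x$.
Since $f$ increases on exactly one side, $x$ is critical for exactly one of $f_B$ and $f'$.
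If $x$ is a saddle, it has index 1 or 2.
If $x$ is an extremum of $f|_{\partial B}$, it is a local extremum, because the nearby levels of the filling are disks.
As $\chi(\partial B)=2$, we obtain
\begin{equation}\label{EQ:cost}
\cost(f_B)+\cost(f')=\cost(f)-2.
\end{equation}
The Morse inequalities give $\cost(f')\ge-2$, so $\cost(f_B)\le\cost(f)$.

Along a generic path, three kinds of events occur on $\partial B$: a critical point of $f$ crosses it, $f|_{\partial B}$ has a birth or death, or two critical values of $f|_{\partial B}$ cross.
With one exception, the filling varies continuously without critical points, and $f_B$ undergoes at most one birth or death.
The exception is a level consisting of two circles that cross at two saddles.
There the filling passes through the model $xy+sz$ at $s=0$.
Near the $z$-axis, $f_B$ has the form $xy+\varphi_s(z)$, where $\varphi_s$ has three monotone parts and the middle one has slope $s$.
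This change is again realized with at most one birth or death.
So the cost never exceeds the larger of its values before and after the event, which proves the last assertion.
Finally, shrink $B$ to a small ball around a regular point, where filling changes nothing.
\end{proof}

Parts (2)--(4) of the next lemma are versions of theorems of Haken, Casson--Gordon~\cite{CG}, Freedman--Scharlemann~\cite{FS} and Waldhausen.
We include proofs because our surfaces may be one-sided and may have boundary.

\begin{lemma}\label{LEM:Haken}
\begin{enumerate}
\item[(1)] Given a disk $D\subset\operatorname{int}N$ in general position, we can remove all local extrema of $f|_{\operatorname{int}D}$ by a $k$-equivalence supported near $D$ and fixing $f|_{\partial D}$.
\item[(2)] Fix a cost and a class in $H_2(N,b;\mathbb Z/2)$.
The equivalence classes of Heegaard surfaces of $N$ correspond, by connected sum, to tuples of equivalence classes in the prime summands, modulo the transfer of stabilizations between summands.
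\item[(3)] If $N$ is obtained from $N'$ by attaching 1-handles away from $b$, then every Heegaard surface of $N$ is obtained by extending a Morse section of $N'$ over the handles in the standard way.
\item[(4)] If $N$ is $S^3$, or a compression body whose ends are $R_-$ and $R_+$, then there is at most one isotopy class of Heegaard surfaces of each cost separating $R_-$ from $R_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Delete the branches of the tree of level curves of $f|_D$ that consist of closed curves.
This gives a function on $D$ without interior extrema, whose level arcs join the same pairs of boundary points.
Place it on the middle disk of a thin ball $D\times I$, and fill the two halves.
All level components of the result are disks, and it is equivalent to the filling of $D\times I$.

(2) Cut along a splitting system of spheres, and fill each new boundary sphere.
Formula~\eqref{EQ:cost} and the analysis of events apply to each sphere.
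Thus a $k$-equivalence or an isotopy of the spheres changes the resulting tuple only by isotopies and transfers of stabilizations.
Any two splitting systems are related by adding and deleting disjoint spheres, and a superfluous sphere only fills a ball.
Hence the tuple is an invariant of the equivalence class.
Conversely, apply (1) to each sphere minus a small disk.
Then $f$ has only two critical points on each sphere, and $H(f)$ is the connected sum of the tuple.

(3) Apply (1) to a slightly smaller copy of each cocore $D$.
Then $|f|$ has a single critical point on $D$, which is a minimum.
Cut along $D$ and add collars on which $|f|$ increases to $1$.
This creates one local minimum, which cancels the critical point of the 1-handle.

(4) For $S^3$, fill the complement of a small ball.
By (3), the other cases reduce to balls and products.
For a product over a closed surface, the assertion is the theorem of~\cite{ST}.
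For a product over a surface with boundary, apply (1) to a complete system of vertical disks, and fill the remaining ball.
\end{proof}

\begin{lemma}\label{LEM:bundle}
Let $E\subset N$ be an $I$-bundle over a surface $B$ with boundary, such that $E\cap\partial N$ is the horizontal boundary of $E$ and lies in $R$.
Let $\varphi$ be the homeomorphism of $N$, supported in $E$, induced by a homeomorphism of $B$ fixing $\partial B$.
Then every Heegaard surface $S$ is isotopic to $\varphi(S)$.
\end{lemma}

\begin{proof}
Choose $f$ in the $k$-equivalence class of $S$, and an arc $e$ isotopic to a fiber, so that the number $m$ of critical points of $f|_e$ is minimal.
Take the vertical squares over a wedge of loops that is a spine of $B$, with $e$ over its vertex.
By Lemma~\ref{LEM:Haken}~(1), we may assume that $f$ has no local extrema inside these squares.

The level components of a square form a tree, and an arc from the bottom to the top gives a path in this tree.
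The number of critical points on the arc is minimal exactly when this path is the geodesic, apart from monotone overshoots at its turning points.
The overshoots can be retracted without changing that number.
Therefore each square is foliated by arcs with exactly $m$ non-degenerate critical points.
After isotoping $E$ into a thin neighborhood of the squares, the same holds for every fiber of $E$.

The fiberwise critical points form horizontal surfaces, and $f|_E$ is determined up to isotopy by its restrictions $u$ to them.
Choose the sign so that a given horizontal surface consists of fiberwise maxima.
Its contribution to the cost is twice the number of minima of $u$, plus a term determined by the germ of $u$ at the boundary.
Let $\beta$ be a function without local minima that is almost constant over the support of $\varphi$ and drops steeply outside it.
Replace $u$ with a smoothing of $\max(u,\beta+t)$, and increase $t$.
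No minimum is created, and eventually $u=\beta+t$ over the support of $\varphi$.
The functions $\beta$ and $\beta\circ\varphi$ are joined through functions without local minima, since two handle decompositions of a surface relative to its boundary without 0-handles are related without introducing 0-handles.
Doing this on all the horizontal surfaces, we see that $f$ is $k$-equivalent to $f\circ\varphi$.
\end{proof}

\begin{Def}{\rm
Fix $k$.
A {\it decoration} of a surface $\Sigma$ in $(N,b)$ is a class of Morse sections with zero set $\Sigma$, under $k$-equivalences that keep the zero set fixed.
}\end{Def}

Thus a decoration is a choice of a two-sided Heegaard surface in each component of $N\cut\Sigma$, separating $\widetilde\Sigma$ from $R$, with total cost at most $k$, up to isotopy and stabilization within this bound.
It determines an isotopy class of Heegaard surfaces of $N$ of cost $k$, which we call its {\it amalgamation}.

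A surgery of $\Sigma$ along a disk is the result of filling a ball around the disk.
By Lemma~\ref{LEM:filling}, it carries decorations to decorations and preserves the amalgamation.
Fillings of disjoint balls commute, and the filling of a ball absorbs the fillings of smaller balls inside it.

Suppose that $N$ is irreducible.
The {\it reduction} of $\Sigma$ is obtained by deleting every component that lies in a ball whose boundary misses $\Sigma$.
This is also a filling.
By Lemma~\ref{LEM:Haken}~(2), applied to the components of $N\cut\Sigma$, the resulting decoration does not depend on the balls, or on whether we also reduced before a surgery.
Here and below, decorations of reduced surfaces are compared up to homeomorphisms of the complementary pieces fixing their boundaries.
These pieces are irreducible.
A {\it degeneration} is a sequence of isotopies, surgeries and reductions.

\section{A classification of spatial surfaces}\label{SEC:statements}
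A {\it spatial surface} is a compact surface embedded in $S^3$, given as a subcomplex of a triangulation.
Our main results are the following two theorems.

\begin{thm}\label{THM:main}
There is an algorithm that decides whether two spatial surfaces are ambient isotopic in $S^3$.
The same holds if the isotopy is required to respect orientations of the surfaces, or labels on their components and complementary regions.
\end{thm}

\begin{thm}\label{THM:Heegaard}
Let $N$ be a compact connected 3-manifold that embeds in $S^3$, and let $b\subset\partial N$ be a closed 1-manifold.
\begin{enumerate}
\item[(1)] For each $k$, there are finitely many equivalence classes of Heegaard surfaces of cost $k$ in $(N,b)$.
There is an algorithm that, given $(N,b,k)$, lists exactly one surface from each class.
\item[(2)] For irreducible $N$, there is an algorithm that decides whether two connected two-sided incompressible surfaces in $(N,b)$ are equivalent.
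\end{enumerate}
\end{thm}

\begin{rmk}{\rm
An equivalence between two surfaces can be found by enumeration whenever it exists.
So the list in (1) also decides equivalence of Heegaard surfaces.
We make no claim about isotopy inside $N$, and we do not estimate running times.
}\end{rmk}

We use the following two known results.
The first follows from \cite[Theorem~6.1.6]{Matveev} by making the boundary patterns asymmetric.
The second is the main result of~\cite{McCullough}.

\begin{thm}[Matveev]\label{THM:Matveev}
Let $X$ and $X'$ be irreducible with non-empty boundary, and let $\Gamma\subset\partial X$ and $\Gamma'\subset\partial X'$ be graphs with incompressible complements.
One can decide whether a given homeomorphism $\Gamma\to\Gamma'$ extends to a homeomorphism $X\to X'$.
In particular, one can decide whether a given homeomorphism $\partial X\to\partial X'$ extends.
\end{thm}

\begin{thm}[McCullough]\label{THM:McCullough}
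Suppose that a homeomorphism of $X$ restricts on $\partial X$ to a product of Dehn twists about disjoint curves.
Then this restriction is isotopic to that of a product of twists about embedded disks and annuli bounded by copies of these curves.
\end{thm}

\section{A bounded position for a family of surfaces}\label{SEC:bounded}
In this section $N$ is irreducible with non-empty boundary, and $k$ is fixed.
A {\it family} is a smooth family of decorated surfaces $\Sigma_p$ in $(N,b)$, with $p$ in a square, except that a neck may pinch along finitely many transverse curves in the square.
Across such a curve, the surface and its decoration change by the corresponding surgery.
Each $\Sigma_p$ is obtained, up to spheres, by surgeries from a surface of cost at most $k$.
This bounds $\chi_-(\Sigma_p)$ and the number of components other than spheres.

We assume that the left side of the family is an explicitly given path, and that the right side is the image of an explicitly given path under an unknown homeomorphism $h$ fixing $\partial N$.
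A quantity is {\it bounded} if it is at most a constant $C$ that can be computed from $N$, $b$, $k$ and the two given paths.
A lower-case $c$ denotes a computable constant that depends only on $N$.
Both may change from line to line.
A configuration in $N$ is bounded if it has a triangulation with a bounded number of simplices that subdivides the given triangulation of $\partial N$.
This condition is invariant under equivalence.

\begin{prop}\label{PROP:bounded}
Given such a family, there is a cell decomposition of a square with a reduced decorated surface $\Sigma_\tau$, and a graph filling $\Sigma_\tau$, for each cell $\tau$, satisfying the following conditions.
\begin{itemize}
\item If $\tau$ is a face of $\tau'$, then $\Sigma_\tau$ degenerates to $\Sigma_{\tau'}$ with its decoration.
This degeneration, together with the two graphs, is bounded.
\item On the left and right sides, the $\Sigma_\tau$ are the reductions of the given surfaces.
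\item On the top and bottom sides, the $\Sigma_\tau$ are degenerations of surfaces on the corresponding side of the given family.
\end{itemize}
The same holds if we omit both the assumption and the conclusion on the left and right sides.
\end{prop}

\subsection{Cleaning and tightening}
Let $K\subset N$ be a 2-complex, which may move by isotopy with $p$.
A component of $\Sigma_p$, possibly singular, is {\it counted} unless all its nearby smoothings consist of spheres.
The {\it trace} is the intersection of $K$ with the counted components, and the {\it weight} of an edge is the number of points of the trace on it.

We always perturb to general position.
Then each $\Sigma_p$ fails to be transverse to $K$ at no more than two points, which have finitely many local models.
The trace at a nearby parameter is obtained from the trace at $p$ by a bounded number of local changes and the deletion of some components.
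Each estimate below compares the new trace at $p$ with the old trace at a suitable nearby parameter, and the local changes are absorbed in $C$.

\begin{lemma}\label{LEM:clean}
By surgeries near $K$ and disjoint from it, we can change the family so that the trace on each face has a bounded number of inessential closed curves.
\end{lemma}

\begin{proof}
For each $p$, choose a thin regular neighborhood of $K$ whose frontier is transverse to $\Sigma_p$.
Surger along all curves of intersection that are inessential in the frontier, innermost first.
This can be done smoothly over a neighborhood of $p$.
It puts each smooth inessential circle in a face on a sphere component.
Cover the square by finitely many such neighborhoods, with multiplicity at most three and with disjoint frontiers.
Switch the surgeries on successively as $p$ enters each neighborhood.
Different neighborhoods use disjoint balls, which avoid the old pinches, so the decorations are consistent.
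\end{proof}

We call this {\it cleaning along $K$}.
It does not increase any weight on $K$.
We clean along the current complex before every use of the next lemma.

\begin{lemma}\label{LEM:tight}
Let $G$ be a face that is a disk or an annulus.
The following curves in $G$ can be chosen continuously in $p$.
\begin{enumerate}
\item[(1)] For an arc or circle $e\subset\partial G$, a curve $e_p$ parallel to $e$, with the same ends, that crosses once each arc of the trace with exactly one end on $e$, and has at most $C$ further points on the trace.
If $e$ consists of two consecutive sides, we can also choose an arc from their common vertex to $e_p$ that crosses once each arc joining these sides, and has at most $C$ further points on the trace.
\item[(2)] If $G$ is an annulus whose boundary has bounded weight, a spanning arc with one end fixed and one end free that crosses each essential circle of the trace once, and has at most $C$ further points on the trace.
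\end{enumerate}
Likewise, suppose that an annulus is divided into disks by a fixed graph of bounded weight, and that a spanning arc has continuously prescribed ends and a homotopy class crossing the graph a bounded number of times.
Then it can be chosen to meet the graph and the trace a bounded number of times.
\end{lemma}

\begin{proof}
Triangulate the square so that the type of the trace is constant on each open simplex $\tau$.
In (1), call a component of the trace over $\tau$ {\it protected} if it is a smooth transverse arc or essential circle at every vertex of $\tau$.
In (2), protect only such circles, and in the last case protect nothing.
The unprotected part is a graph of bounded size.

Let $\mathcal E_\tau(m)$ be the space of curves that meet the protected part transversely in the prescribed way, and meet the unprotected part in at most $m$ points, counted with multiplicity.
If $e$ is a circle, we require that no protected circle lie between $e$ and $e_p$.
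The space of all curves with the prescribed protected crossings is contractible, because it reduces to spaces of curves in a given isotopy class in the complementary regions.
Only a bounded number of these regions meet the unprotected part.
In them, there are finitely many combinatorial positions with at most $m$ crossings, and finitely many elementary moves between these positions.
Therefore, by searching for paths and null-homotopies, we can compute $m'$ such that $\mathcal E_\tau(m)\to\mathcal E_\tau(m')$ is trivial on $\pi_0$ and $\pi_1$.
The number $m'$ depends only on $m$ and the size of the unprotected part.

Now choose curves with bounded $m$ near the vertices of the triangulation.
Extend them over neighborhoods of the edges, and then over the triangles.
At each step the earlier choices lie in the next space $\mathcal E_\tau$, because the protected part and the counted part only shrink.
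\end{proof}

Moving $e$ to $e_p$ is called {\it pushing $e$ across $G$}.
Every other face at $e$ is extended by a parallel copy of the strip between $e$ and $e_p$.

Two consequences will be used without mention.
If the edges of $K$ have bounded weight, then any fixed subdivision of its disk faces can be given bounded weight, by adding one arc at a time.
Any fixed graph running close to the edges then has bounded weight too.

We also explain how the left and right sides are kept fixed.
Each modification below is the end of a homotopy of families.
We attach the restriction of this homotopy to the two sides as collars of the square.
Our estimates are local in $p$, so they keep the weights bounded near the sides at every stage.
The proof of Lemma~\ref{LEM:tight}, with no arc protected, then bounds the weights during the homotopies in these collars.

\subsection{A fixed 2-complex}
Cut $N$ along a maximal system of compressing disks for $\partial N$.
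From a collar of each resulting boundary component other than a sphere, remove an arc with both ends on that component.
By~\cite{Myers}, we can choose the arc so that the rest of the collar is irreducible, $\partial$-irreducible, atoroidal and anannular.
The resulting manifolds, other than balls, are then anannular.
Their JSJ tori are incompressible in $N$, and cut them into hyperbolic pieces and interior Seifert pieces.
The hyperbolic pieces have cusps or totally geodesic boundary.
Each Seifert piece has a planar base orbifold of negative Euler characteristic, since it lies in $S^3$.

Let $K^0$ be the 2-complex made of the following parts:
\begin{itemize}
\item[(a)] $\partial N$, the compressing disks, and a tube with a meridian disk around each arc;
\item[(b)] the canonical decomposition of each hyperbolic piece into truncated convex polyhedra~\cite{EP,Kojima};
\item[(c)] a thin tube with a meridian disk around each exceptional fiber;
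\item[(d)] each torus between two Seifert pieces, with one fiber from each side as edges.
\end{itemize}
We leave a product region between adjacent hyperbolic pieces.
This complex is computable~\cite{JT,FP,Kuperberg}.
Its complementary regions are balls and products $F\times S^1$ with $F$ planar.

A torus in $S^3$ has two {\it distinguished slopes}, which are null-homologous on its two sides.
Since $h$ extends to $S^3$, it respects them.
We use them to make all later choices of slopes.
By the uniqueness of the decompositions and Mostow rigidity, we may assume that $h$ acts on a neighborhood of $K^0$ by a combinatorial symmetry.
Thus the weights on $K^0$ are bounded on both sides of the square.

We now bound them on the whole square.
The edges on $\partial N$ have bounded weight, and the edges of (a) run close to a subdivision of $\partial N$ and the disks.
So (a) is settled, and so are the edges of (b) on the geodesic boundary.

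\subsection{The hyperbolic pieces}
Let $X$ be a hyperbolic piece.
Its edges and faces are {\it interior}, lie on a {\it cusp} torus, or lie on the geodesic boundary.
We never move the last kind.
After resolving tangencies, the trace meets the boundary of each polyhedron in closed curves.
The {\it length} of a curve is its number of points on edges.
Spanning the curves by disks gives a surface $\widehat\Sigma\subset X$.
If $\kappa$ denotes $\chi_-$ of the counted part of $\Sigma_p\cap X$, then $\chi_-(\widehat\Sigma)\le\kappa+C$.

A {\it link curve} runs through interior faces parallel to the boundary of a cusp face.
An {\it edge curve} encircles an interior edge and crosses just four cusp edges.
Let $q$ be the total length of all the other curves.
An arc of the trace is {\it bad} if it has both ends on the same interior or cusp side of a face, or if it joins an interior side to an adjacent cusp side.
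Let $r$ be the number of bad arcs.

\begin{lemma}\label{LEM:area}
We have $q\le c(r+\kappa)+C$.
\end{lemma}

\begin{proof}
Define the area of a curve as the sum of the exterior dihedral angles that it crosses, minus $2\pi$, where boundary edges have angle $\pi/2$.
The areas add up to $-2\pi\chi(\widehat\Sigma)$.
Every curve has area at least $(\text{length})/c-2\pi$.
So it suffices to show that the area is positive for each curve counted in $q$ that has no bad arc and misses the geodesic boundary.
We recall the argument (cf.~\cite{FG}).

By~\cite{BB}, a closed path without backtracking in the dual graph of the polyhedron has angle sum at least $2\pi$, with equality only around an ideal vertex.
This settles the curves that meet no cusp face.
Suppose that the curve has exactly one arc in a cusp face.
Close up the rest of it around that vertex in the two possible ways.
Neither path backtracks, and they are not both vertex links.
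Adding the two inequalities shows that the interior angle sum exceeds $\pi$, as required.
A curve with at least two arcs in cusp faces crosses four right angles.
Its area vanishes only if it crosses nothing else, and then it is an edge curve.
\end{proof}

We use two kinds of moves.
The first pushes an interior edge across an interior face, or a cusp edge across a cusp face.
The second takes an interior side and an adjacent cusp side of an interior face, and pushes them together across that face.
Their common vertex moves along the arc given by Lemma~\ref{LEM:tight}~(1), and it drags the cusp torus.

Give interior points a fixed multiplicity larger than every valence, and let $w$ be the resulting total weight.
A move that removes $\rho$ bad arcs lowers $w$ by at least $\rho-C$, and alters at most $c\rho+C$ arcs.
It raises $\kappa$ by at most $C$.
Indeed, apart from boundedly many changes, the second move only cuts $\Sigma_p\cap X$ along arcs.
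A {\it cycle} consists of all the moves, performed once each in a fixed order.
A bad arc survives until its own move unless it is altered or ceases to be counted.
Hence a cycle lowers $w$ by at least $r/c-C$.

These moves do not bound $w$, since the surface can spiral around a cusp.
We will cut off the spiral instead.
To do so for all $p$ at the same moment, we need to know that $q$ cannot grow suddenly.
The count of disks in the next proof is modeled on Ahlfors' theory of covering surfaces.

\begin{lemma}\label{LEM:growth}
After $j\ge1$ cycles, the new value of $q$ is at most $cjq+C(j)(1+\kappa)$.
\end{lemma}

\begin{proof}
Put $t=cj$ for a large $c$, and write $E=ctq+C(j)(1+\kappa)$, with changing constants.
We first show that the moves remove at most $E$ points from interior edges.
Points that merely cease to be counted are not regarded as removed.

Fix a cusp $T$ and an end of an interior edge at a vertex $v\in T$.
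The numbers of link curves over the faces of $T$ agree with a single number $L$ up to $cq$.
We may assume that $L>cq$.
Then no edge curve meets $T$.
Let $T'$ be a parallel torus just beyond all these link curves.
Both $T$ and $T'$ meet $\widehat\Sigma$ in at most $cq$ arcs.

Abelian subgroups of $\pi_1X$ are separable~\cite{Hamilton}.
So there is a finite regular cover, of degree $d$, in which the tori over $T$ have fundamental group contained in $t\,\pi_1T$.
In their 1-skeleta choose a grid $\Lambda$ of length at most $cd/t$ that cuts them into $d/t^2$ disk regions of diameter at most $ct$.
We arrange that each region contains a lift of $v$ at distance at least $t/c$ from $\Lambda$.
Between the lifts of $T$ and $T'$, there are {\it walls} over $\Lambda$ and {\it columns} over the regions.

Let $A$ be the graph formed by the arcs of link curves in the walls.
It is an $L$-sheeted cover of $\Lambda$ away from at most $cqd/t$ defects, and the walls contain at most $cqd/t$ other arcs.
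So the complement of $A$, in the components of the lifted surface that meet $A$, has Euler characteristic at least $(L-E)d/t^2$.
It therefore has at least this many disk components.
Discard the disks that touch a defect or another arc in a wall.
The boundary of each remaining disk covers the boundary of a region, and the degrees add up to at most $(L+E)d/t^2$.
Hence some column has at least $L-E$ disks $\Delta_i$ of degree one.
Their boundaries are parallel circles on its wall.

Suppose that $\Delta_i$ reaches $T'$.
Form a loop in the column by going in $\Delta_i$ from the wall to $T'$, along $T'$ to the wall, and back along the wall.
We can choose the part on $T'$ to meet the surface at most $ctq$ times.
By counting intersections modulo two, this part meets every disk whose boundary lies between $\partial\Delta_i$ and $T'$.
Thus at most $ctq$ of the disks reach $T'$, and the same holds for $T$.
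Discard them.
Discard also the at most $C(j)$ disks affected by the bounded errors of the moves.
At least $L-E$ disks remain, and each lies inside the column.

After a move, each arc in an interior face is a concatenation of earlier arcs, joined at points on the sides of that face.
Thus it represents a path in the original trace.
A lifted face has only two interior edges at a given lifted cusp, and they are adjacent.
By induction on the number of moves, an initial segment of such a path that stays in $\Delta_i$ projects within distance $cj$ of its starting point.
By the choice of $t$, a path that starts on $\Delta_i$ over the central vertex cannot reach $\partial\Delta_i$.
So the points of $\Delta_i$ on the central edge are removed only in pairs with each other.
Their number is odd, and hence one of them is never removed.
Thus at least $L-E$ points survive at this end of the edge, which proves the claim.

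Consequently, at most $E$ link curves are altered.
Edge curves form chains around edges, with at most $cq$ ends, and each move advances at most one step along a chain.
So at most $E$ edge curves are altered.
The moves create at most $c$ cusp points for each interior point removed.
Therefore all altered curves have total length at most $E$.
\end{proof}

\begin{lemma}\label{LEM:hyperbolic}
The weights on part {\rm(b)} of $K^0$ can be made bounded.
\end{lemma}

\begin{proof}
We describe a procedure that replaces $w$ by at most $w/2+C$.
Repeating it proves the lemma.

First clean along the cusp tori alone.
The surgery disks may cross interior edges.
Each new counted point comes from a curve that encloses a vertex, and such a curve crosses a cusp edge.
So the weight becomes at most $cw+C$.
The tori are incompressible, and only boundedly many counted curves on them are now inessential.
Hence $\kappa\le C$.

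Next perform $n$ cycles, and let $q_i$ be the value of $q$ after the $i$-th one.
Lemmas~\ref{LEM:area} and~\ref{LEM:growth} give
\[
\sum_{j=1}^n q_{n-j}\le cw+C(n),\qquad q_n\le cj\,q_{n-j}+C(n).
\]
Therefore $q_n\le cw/\log n+C(n)$.

We now remove the edge curves.
For each interior edge $e$ with both ends on cusps, choose an adjacent interior face.
Slide the ends of $e$ along the two adjacent sides of this face, past the arcs parallel to $e$, and push $e$ across these arcs.
Then go once around each end of $e$, pushing each cusp edge across the cusp face that precedes it.
All but $cq_n$ of the parallel arcs continue around $e$ in edge curves.
These steps turn them into closed curves in faces, which disappear on cleaning.
The curves other than link curves then have total length at most $cq_n+C$.

Finally we remove the link curves.
Each interior edge has a point that separates the link curves of its two ends, with at most $cq_n+C$ exceptions.
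Slide the cusp vertices along the edge until they are close to this point, and push each cusp edge across its interior face.
In both of the last two steps, the acceptable positions of a vertex form an interval, so a partition of unity makes the choices continuous.
The total weight is now at most $cq_n+C$.
It remains to fix $n$ so large that this is at most $w/2+C$.
\end{proof}

\subsection{The Seifert pieces}
\begin{lemma}\label{LEM:fiber}
In each Seifert piece, the exceptional fibers and one regular fiber near each boundary torus can be given bounded weight.
\end{lemma}

\begin{proof}
Choose a spine of the base orbifold whose vertices include the corresponding points.
Its preimage is a 2-complex with circles as edges and annuli as faces.
Let $w$ be its weight, and let $r$ be the number of arcs with both ends on one boundary circle of a face.

If a fiber of multiplicity $m$ has weight $w_v$, the numbers $mw_v$ agree with a single number $d$ up to $cr$.
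So the trace has Euler characteristic $d\chi^{\rm orb}$ up to $cr+C$, where $\chi^{\rm orb}<0$ is that of the base.
The boundary curves of its neighborhood in $\Sigma_p$ lie on incompressible tori.
All but $cr+C$ of them run monotonically around the base or are parallel to a fiber, and these bound no disks.
Since $\chi_-(\Sigma_p)$ is bounded, we get $w\le cr+C$.

On each circle, choose continuously two points that divide its weight in half, up to $C$.
Push the complement of each of these points across each adjacent sheet of each face.
A returning arc that encloses at most a third of the points of the circle avoids one of the two chosen points.
A longer one has a definite proportion of the weight on short arcs beneath it.
So a cycle of these pushes lowers $w$ by at least $r/c-C\ge w/c-C$.
Repeating cycles proves the lemma.
\end{proof}

Taking the tubes thin, we have settled part (c) of $K^0$.

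\begin{lemma}\label{LEM:torus}
The weights on part {\rm(d)} of $K^0$ can be made bounded.
\end{lemma}

\begin{proof}
We have a product $T\times[0,1]$ with curves $e_i\subset T\times\{i\}$ of bounded weight and of different slopes, for $i=0,1$.

{\bf Step 1:} we bound the number of curves on a torus.
Clean along $T_0=T\times\{0\}$.
Join $e_1$ by an annulus to a curve in $T_0$, and push that curve across the annulus.
We get a curve $e_1'$ of bounded weight on a torus $T_1$.
In the product between $T_0$ and $T_1$, the counted surface is obtained from a collar of the trace on $T_0$ by attaching bands, apart from boundedly many changes.
Cap off its inessential boundary curves.
All but boundedly many components that meet $T_1$ in essential curves are then annuli, and contain an essential curve of $T_0$.
So if $T_1$ has many essential curves, then $T_0$ has almost as many curves of the same slope.
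This slope crosses $e_0$ or $e_1'$, both of which have bounded weight.
After cleaning, $T_1$ therefore carries a bounded number of curves.

{\bf Step 2:} we bound the second edge.
By Lemma~\ref{LEM:tight}~(2), choose a spanning arc of $T_1\cut e_1'$ of bounded weight.
Let $\delta$ be the intersection number of the two slopes.
Represent the slope of $e_0$ by a curve $e\subset T_1$ made of $\delta$ parallel copies of this arc, joined by parallel arcs that spiral monotonically in a thin collar of $e_1'$.
The number of turns may be large, but each turn has bounded weight.
For all but boundedly many points $x$ of the trace on $e$, following the trace across the collar to its $\delta$-th next crossing leads to a point $\varphi(x)$ one turn further along $e$.
Thus $\varphi$ moves these points forward along $e$ by between $1$ and $C$ places.

Join $e$ to $e_0$ by an annulus $A$, and let $m$ be the number of arcs of the trace in $A$ with both ends on $e$.
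Together with the trace on $T_1$, they form a graph of Euler characteristic $-m$, up to $C$.
Hence at least $m-C$ boundary curves of its neighborhood bound disks in $\Sigma_p$.
With boundedly many exceptions, each such curve uses at least two of the at most $2m+C$ arcs of the trace in $T_1\cut e$.
So all but boundedly many use exactly two.
Such a curve joins two arcs of $A$ by a pair of parallel strands across $T_1\cut e$.
It follows that, for all but boundedly many arcs with ends $x,y$, there is also an arc with ends $\varphi(x),\varphi(y)$.
These two arcs do not cross, so the first encloses at most $C$ points.

Therefore each point of $e\cap e_1'$ is enclosed by a bounded number of arcs in $A$.
Push the $\delta$ arcs of $e$ between these points across $A$.
Since $e_0$ has bounded weight, so does the resulting curve, and $e_1'$ has not moved.
\end{proof}

\subsection{The proof of Proposition~\ref{PROP:bounded}}
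\begin{proof}
All weights on $K^0$ are now bounded.
Let $P=F\times S^1$ be a complementary product.
Call outer the boundary torus facing a fixed component of $\partial N$, and join it to each of the other boundary tori by a vertical annulus $A_i$ whose boundary has bounded weight.
These annuli cut $P$ into a solid torus $V$.

By Lemma~\ref{LEM:tight}~(2), choose spanning arcs $a_i\subset A_i$ with fixed ends on the outer torus.
By the last part of that lemma, join their ends by arcs in $\partial P$ to form the boundary of a meridian disk $D$ of $V$.
Sliding the free end of $a_i$ only translates the arc on the inner torus, so the required homotopy classes stay bounded.
The disk $D$, with its sides identified, is a section of $P$.
Let $K_p$ be the union of $K^0$ with all these annuli and disks, and clean along it.
Its complementary regions are balls.
The trace is bounded, except for essential circles in the $A_i$, each crossing $a_i$ once, and the arcs of $D$ that end on them.

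On the right side, the given path is bounded with respect to the annuli $h(A_i)$ instead.
Two such systems of annuli are related by a sequence of slides.
Each slide replaces one annulus by an annulus close to $\partial V$, and keeps the section.
The old complex, the new complex and their union all have the property just stated, with a larger constant.
Lemma~\ref{LEM:tight} then restores the original constant through a bounded homotopy.
So we can attach one strip to the square for each slide without enlarging the bound.
Along the line where the complex changes, we use the union.

For each $p$, fill the complementary balls of a thin neighborhood of $K_p$, and reduce.
If a pinched neck lies on $K_p$, we open it first.
Call the resulting decorated surface $\Sigma_p^*$.
It is constant on the cells of a finite decomposition of the square.
At nearby parameters we use a thinner neighborhood, and therefore larger balls.
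So $\Sigma_p^*$ degenerates to the nearby surfaces, compatibly with decorations, by changes near the at most two non-transverse points.
Along a line where the complex changes, it degenerates in the same way.

We check that this configuration is bounded.
Uncounted components give only spheres, which have been deleted.
An arc of $D$ joining two essential circles is spanned in $\Sigma_p^*$ by an annulus, which we may take to be vertical.
The remaining part of the trace on $D$, and the intersection of $D$ with $\partial P$, lie in boundedly many polygons with boundedly many sides.
Hence $N$ is the union of a bounded part, containing all the changes, and products $F_0\times S^1$ with the given sections.
Here $F_0$ has bounded topology, and the surface meets $F_0\times S^1$ in $\gamma\times S^1$.
The 1-manifold $\gamma$ has a bounded number of endpoints.
Its closed components give tori, so their number is bounded as well.
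Thus $(F_0,\gamma)$ has a bounded triangulation, however often $\gamma$ crosses the arcs $a_i$.

As the filling graph, take the trace and erase the circles that lie inside chains of vertical annuli.
It is bounded in this triangulation, and so are the graphs at nearby parameters.
Finally, label the cells on the left and right sides by the reductions of the given surfaces.
These degenerate in a bounded way to the corresponding $\Sigma_p^*$.
\end{proof}

\section{The proofs of Theorems~\ref{THM:main} and \ref{THM:Heegaard}}\label{SEC:proof}
\subsection{The proof of Theorem~\ref{THM:Heegaard}}
\begin{proof}
We show (1).
There are finitely many classes in $H_2(N,b;\mathbb Z/2)$, and equivalences preserve them because $N$ embeds in $S^3$.
We fix one.
By Lemma~\ref{LEM:Haken}, we may assume that $N$ is irreducible, and that it is neither $S^3$ nor a compression body with ends $R_\pm$.
We argue by induction on
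\[
\mu(N,k)=2+2k-|R|.
\]
If $S$ is a two-sided Heegaard surface of cost $k$, then $\mu$ equals $2(1-\chi(S))$ minus the sum of $1-\chi$ over the components of $R$.
Each compression lowers this sum over the non-spherical components.
So $\mu\ge0$, with equality only for a product.

A reduced surface has {\it type $\pm$} if it is parallel to $R_\pm$, and it is {\it simple} otherwise.
In the one-sided case every reduced surface is simple.
Let $\Sigma$ be reduced and decorated, with complementary pieces $X_1,\dots,X_m$ of costs $k_1,\dots,k_m$.
Since $|\widetilde\Sigma|\ge2(m-1)$, we have
\[
\sum_i\mu(X_i,k_i)\le\mu(N,k)+2(m-1)-|\widetilde\Sigma|\le\mu(N,k).
\]
If one term equals $\mu(N,k)$, then each component of $\Sigma$ cuts off a product with a component of $R$, and so $\Sigma$ has type $+$ or $-$.
Hence all pieces of a simple surface have smaller $\mu$.
By induction, its decorations form a finite set that we can compute.

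No surface of one type degenerates to a surface of the other type.
Indeed, a degeneration of a copy of $R_+$ is the inner boundary of a compression body built on $R_+$.
If it were parallel to $R_-$, then $N$ would be a compression body.

Given a bound $C$, we construct a finite graph $\mathcal G_C$.
Its vertices are the simple decorated surfaces with triangulations of size at most $C$.
We join two vertices in either of the following cases:
\begin{itemize}
\item they are related by a degeneration of size at most $C$;
\item they are related, with their decorations, by an equivalence whose restriction to the surfaces is simplicial on subdivisions of size at most $C$.
\end{itemize}
The first relation is computed by performing the fillings on a representative and identifying the result by induction.
The choice of representative does not matter, since disks in the irreducible pieces are determined by their boundaries.
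The second relation is computed piece by piece, by Theorem~\ref{THM:Matveev} and induction.
Vertices in one component of $\mathcal G_C$ have equivalent amalgamations.

Let $S$ be a two-sided Heegaard surface of cost $k$.
It is simple and has a natural decoration.
Pinching a complete system of disks on either side gives a path from type $-$ through $S$ to type $+$.
Regard it as a family constant in the horizontal direction, and apply Proposition~\ref{PROP:bounded} without side conditions.
The top has no cell of type $-$, the bottom has no cell of type $+$, and no cell of one type is a face of a cell of the other.
So some cell is simple.
Thus $S$ is equivalent to the amalgamation of a vertex of $\mathcal G_C$, where $C$ depends only on $(N,b,k)$.
For one-sided $S$ the same follows from the constant family.
This gives a finite list containing every class.

It remains to decide whether two members $S$ and $S'$ of the list are equivalent.
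Choose paths through them as above, and let $C$ be the bound of Proposition~\ref{PROP:bounded} for these paths.
We claim that, if they are equivalent, then they lie in one component of $\mathcal G_C$.

Suppose that $S$ is isotopic to $h(S')$.
Carry the path of $S$ along this isotopy.
Any two complete disk systems of a compression body are joined by a sequence in which consecutive systems are disjoint.
Pinching the disks of consecutive systems independently, we extend the family until its right side is the image under $h$ of the path of $S'$.
After reduction, its top has type $+$ and its bottom has type $-$.

Apply Proposition~\ref{PROP:bounded}, and take the barycentric subdivision.
Let $U_\pm$ be the full subcomplex on the vertices that are simple or of type $\pm$.
The two subcomplexes cover the square.
The vertices corresponding to $S$ and $h(S')$ are joined in $U_+$ along the upper half of the boundary, and in $U_-$ along the lower half.
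By the Mayer--Vietoris sequence, they are joined in $U_+\cap U_-$.
Each edge of this path is a bounded degeneration between simple surfaces.
Two consecutive edges give two triangulations of their common surface.
Its filling graph is bounded in both, so they are joined by an edge of the second kind.
This proves the claim.
In the one-sided case we use the isotopy alone, and every horizontal path in the square will do.

We show (2).
We may assume that $\partial N\ne\emptyset$.
Choose any decoration of the first surface.
Use the graph defined in the same way, with no decorations and with only inessential surgeries.
Every degeneration of an incompressible surface in an irreducible manifold has a reduction isotopic to that surface.
So Proposition~\ref{PROP:bounded}, applied to an isotopy, shows as above that two surfaces are equivalent exactly when they lie in one component of this graph.
\end{proof}

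\subsection{The proof of Theorem~\ref{THM:main}}
We need the following form of the characteristic submanifold theory~\cite{Johannson1}.

\begin{lemma}\label{LEM:window}
Let $X$ be irreducible, and let $P\subset\partial X$ be a closed 1-manifold such that $\partial X\setminus P$ is incompressible.
We can compute the following objects, which are preserved up to isotopy by homeomorphisms of pairs $(X,P)$:
\begin{itemize}
\item a union $E$ of $I$-bundles over surfaces of negative Euler characteristic, with horizontal boundary in $\partial X\setminus P$;
\item a graph $\Gamma\subset\partial X$ that contains $P$ and the boundary of $E\cap\partial X$, and cuts the rest of $\partial X$ into disks, annuli, spheres and tori.
\end{itemize}
\end{lemma}

\begin{proof}
If $X$ is a ball, take $\Gamma=P$.
Otherwise double $X$ along the exterior of $P$ in $\partial X$, and take the JSJ decomposition, made invariant under the reflection.
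The Seifert pieces in which the mirror is horizontal give the $I$-bundles.
The other Seifert pieces meet the mirror in annuli and tori.
In a hyperbolic piece the mirror is totally geodesic.
There we take all closed geodesics of the mirror up to the least length at which they fill.
Let $\Gamma$ consist of these geodesics, $P$, and the curves where the JSJ tori cross the mirror.
Invariance follows from Mostow rigidity.
The decomposition is computable by~\cite{JT,Matveev}, and the hyperbolic structures are computable over the algebraic numbers~\cite{Kuperberg}.
\end{proof}

A {\it problem} consists of two 3-manifolds $M$ and $M'$, properly embedded surfaces $S\subset M$ and $S'\subset M'$, and a homeomorphism $\partial M\to\partial M'$.
The components of the surfaces, their sides and the complementary pieces may be labeled.
A {\it solution} is an extension $(M,S)\to(M',S')$ that respects the labels.
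By trying finitely many cases, we may always assume that all labels are distinct.

Suppose that a solution, if one exists, can be chosen to carry a given graph or surface to a known one by one of finitely many known maps.
Then we can remove its regular neighborhood and obtain finitely many new problems.
We call this {\it freezing}.
Disk and sphere components of $S$ can be frozen.
So can tori.
Indeed, embed the component of $M$ in $S^3$, and attach the same complement to $M'$.
A solution extends over this complement, so it respects the distinguished slopes.

\begin{prop}\label{PROP:problem}
There is an algorithm that decides whether a problem has a solution.
\end{prop}

\begin{proof}
Replace each one-sided component by the frontier of its neighborhood, from which it can be recovered.
Give a component with $\chi<0$ the complexity $(-\chi,\text{genus})$, ordered lexicographically.
We argue by induction on the multiset of these complexities.
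Every construction below is made in both $M$ and $M'$, and we discard the cases in which the results do not correspond.

We make three preliminary reductions, none of which raises the complexity.
First, we freeze the disks, spheres and tori of $S$.
Second, we split the pieces of $M\cut S$ into prime summands.
This loses nothing, because each summand has boundary, and a piece is determined relative to its boundary by its summands.
Third, we cut along disks in $M\setminus S$ until $\partial M\setminus\partial S$ is incompressible.

{\bf Case 0:} all components of $S$ are annuli.
Extend the boundary map over $S$ in any way.
The other extensions differ from it by twists about the cores of the annuli.
By Theorem~\ref{THM:Matveev}, we decide whether the given map on $\partial M$ extends over each piece of $M\cut S$.
If the core of a copy of an annulus bounds a disk in the piece, its twist is free, and we add a spanning arc to the graph in that theorem.
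If extensions exist, we find them, and record their twisting on $\widetilde S$ as a vector $m\in\mathbb Z^{2|S|}$.
By Theorem~\ref{THM:McCullough}, the possible vectors form a coset $m+L$, where $L$ is generated by twists about disks and annuli bounded by the cores.
These disks and annuli are found by normal surface theory~\cite{Matveev}.
A solution exists exactly when some vector of $m+L$ agrees on the two copies of each annulus.
This is a system of linear equations over $\mathbb Z$.

In the remaining cases, let $S_1$ be a component of maximal complexity.

{\bf Case 1:} $S_1$ is compressible on both sides in $M\cut S$.
Let $N$ be the union of the maximal compression bodies on its two sides, which is unique up to isotopy~\cite{Bonahon}.
Then $S_1$ is a Heegaard surface of $N$.
Every component of the frontier $R$ of $N$ has smaller complexity than $S_1$.
Split $N$ along spheres, and compress $R$ maximally into the summands.
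We obtain irreducible manifolds $N_1,\dots,N_m$ with incompressible frontier $R_0$.
The surface $R_0\subset N$ is unique up to homeomorphisms of $N$ fixing $\partial N$.

Let $\mathcal A$ be the set of tuples of equivalence classes of Heegaard surfaces in the $N_i$ that give a surface equivalent to $S_1$ in $N$.
It is non-empty by Lemma~\ref{LEM:Haken}, and it is finite and computable by Theorem~\ref{THM:Heegaard}~(1).
Replace $S_1$ with $R\cup R_0$, and label the new pieces.
The original problem has a solution exactly when the new one has a solution carrying $\mathcal A$ to the corresponding set $\mathcal A'$.
Indeed, such a solution can be corrected inside $N$ so as to carry $S_1$ to $S_1'$.

Apply Lemma~\ref{LEM:window} to each $N_i$, with $P$ the boundary curves of its Heegaard surfaces.
Freeze $\Gamma$, and the disks, spheres and tori of $R_0$.
We claim that a label-preserving homeomorphism of $N_i$ that fixes the frozen part acts trivially on equivalence classes of Heegaard surfaces.
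It is isotopic to a map that preserves the fibers of $E$.
After composing with maps as in Lemma~\ref{LEM:bundle}, we may therefore assume that it restricts on $\partial N_i$ to twists about disjoint curves.
A twist about an annulus is also a map as in Lemma~\ref{LEM:bundle}.
So, by Theorem~\ref{THM:McCullough}, we may assume that it is the identity on $\partial N_i$.
This proves the claim.

Consequently, whether $\mathcal A$ is carried to $\mathcal A'$ depends only on the finite choice made in freezing.
We test each choice, using any homeomorphisms $N_i\to N_i'$ supplied by Theorem~\ref{THM:Matveev}.
The choices that pass give problems of smaller complexity.

{\bf Case 2:} $S_1$ is incompressible on one side.
In the piece on that side, compress the remaining sides of $S$ maximally.
Let $X$ be the resulting component that contains this side of $S_1$.
It is unique up to isotopy.
Apply Lemma~\ref{LEM:window} to $X$, with $P$ the boundary curves of the surfaces.
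If $\Gamma$ cuts $S_1$ into pieces of smaller complexity, freeze $\Gamma\cap S_1$, and we are done.

Otherwise the complement $S_1^\circ$ of a collar of $\partial S_1$ is a horizontal boundary component of an $I$-bundle $E_1\subset E$.
By the maximality of $S_1$, no horizontal boundary component of $E_1$ lies in a surface that was properly compressed.
There are three possibilities.

Suppose first that $E_1$ is a product whose other end lies in $\partial M$ or in another component of $S$.
Add the vertical annuli of $E_1$ to $S$, freeze their boundaries, and delete $S_1^\circ$.
The deleted surface is recovered as a parallel copy of the other end together with the annuli.
The complexity has decreased.

Suppose next that $E_1$ is twisted and that $S_1$ is compressible on the other side.
Add the vertical annuli, replace $S_1^\circ$ with the one-sided core of $E_1$, and freeze all the new boundary curves.
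The core is a one-sided Heegaard surface of the union of its neighborhood with a maximal compression body.
The frontier of this union has components of smaller complexity than $S_1$.
The argument of Case 1 now applies.

In the remaining situation $S_1$ is incompressible on both sides, and we may assume that the preceding arguments fail on both.
Then either $E_1$ is a product joining the two sides of $S_1^\circ$, or there is a twisted $I$-bundle on each side.
The union $N$ of these bundles is irreducible, is bounded by tori, and contains $S_1^\circ$ as an incompressible surface.
Freeze $\partial N$ together with the curves $\partial S_1^\circ$.
The problem inside $N$ is solved by Theorems~\ref{THM:Matveev} and~\ref{THM:Heegaard}~(2).
The problem outside $N$ has smaller complexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
Every orientation-preserving homeomorphism of $S^3$ is isotopic to the identity.
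So it suffices to decide whether such a homeomorphism carries one surface to the other.
Freeze the boundary links, with the framings given by the surfaces.
There are finitely many ways to match their components and orientations.
An orientation of a surface is recorded by labeling its sides.
We obtain finitely many problems, and Proposition~\ref{PROP:problem} decides each of them.
\end{proof}

\section{A bound on Reidemeister moves for spatial surfaces}\label{SEC:diagram}
A handlebody-link is determined by its boundary and a label on the inside.
Thus Theorem~\ref{THM:main} has the following consequence.

\begin{thm}\label{THM:handlebody}
There is an algorithm that decides whether two handlebody-links, of any genera, are ambient isotopic in $S^3$.
\end{thm}

Matsuzaki presents a spatial surface with boundary by a diagram of a graph with trivalent vertices and signed bivalent vertices.
He proves that two such diagrams present ambient isotopic surfaces exactly when they are related by his moves R0--R6~\cite{Matsuzaki}.
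Define the {\it size} of a diagram as its total number of crossings, vertices and components.

\begin{thm}\label{THM:moves}
There is a computable function $\beta$ such that any two diagrams of size at most $n$ that present ambient isotopic spatial surfaces are related by at most $\beta(n)$ moves R0--R6.
The same holds for handlebody-links and the moves of~\cite{Ishii}.
\end{thm}

\begin{proof}
There are finitely many diagrams of size at most $n$ up to planar isotopy.
By Theorems~\ref{THM:main} and~\ref{THM:handlebody}, we determine which pairs present isotopic objects.
For each such pair, a search through sequences of moves terminates.
Let $\beta(n)$ be the length of the longest sequence found.
\end{proof}

\end{document}
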